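\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
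\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
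\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\title{Periods of Hecke Eigensheaves for Split Symmetric Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the period of every cuspidal Hecke eigensheaf over the split symmetric subgroup of a simply connected group is concentrated in one cohomological degree. Unless the central character forces it to vanish, its dimension is the degree of the Hitchin fibration of the symmetric pair. The Langlands transform of the period sheaf is therefore a vector bundle on the stack of irreducible local systems. These symmetric spaces lie outside the scope of the conjectures of Ben-Zvi, Sakellaridis and Venkatesh, except for products of $\SL_2$. The main new ingredient is a Kostant--Rallis type freeness theorem for affine Lie algebras at the critical level.
\end{abstract}

\maketitle
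\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected, semisimple complex group with center $Z$, and let $C$ be a smooth, connected, projective curve of genus $g\geq 2$ with canonical bundle $\Omega$. An involution $\theta$ of $G$ determines a connected subgroup $K=G^\theta$ and a decomposition $\fg=\fk\oplus\fp$. The stack $\cM$ of $K$-bundles $E$ with a section of $\fp_E\otimes\Omega$ carries a Hitchin fibration
\[
h\colon \cM\to\cA .
\]
The oldest case is that of the \emph{split} involution, for which $\fp$ contains a Cartan subalgebra of $\fg$. The basic example is $\SO_n\subset\SL_n$. In the split case $\cA$ is the whole Hitchin base of $G$, the Teichm\"uller component of \cite{Hit} is a section of $h$, and the general fiber is a finite set of points of order two \cite{Sch}.

Hameister and Morrissey \cite{HM} described $h$ on the regular locus for all symmetric pairs. One purpose of their description is relative Langlands duality. The stack $\cM$ is the conormal bundle of
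\[
i\colon \Bun_K\to\Bun_G,
\]
so it is the classical limit of the \emph{period sheaf} $\cP=i_!\C$. Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} predict the Langlands transform of $\cP$ in terms of a sheaf-theoretic $L$-function, and the classical limit of their prediction is studied in \cite{HLM}. Both works assume that $G/K$ has no spherical roots of type N. This excludes every split pair except those in which $G$ is a product of copies of $\SL_2$. The exclusion has an arithmetic counterpart: following Jacquet \cite{Jac}, orthogonal periods are expected to be governed by metaplectic Whittaker coefficients rather than by $L$-values (see also \cite{CO}).

In this paper we show that the Hitchin fibration still controls the period sheaf in the split case. Write $d_G$ and $d_K$ for the dimensions of $\Bun_G$ and $\Bun_K$. Let $\LS^\irr$ be the stack of irreducible de Rham local systems for the dual group $G^\vee$. Each such local system $\sigma$ has a topological type $w(\sigma)\in\pi_1(G^\vee)=\Hom(Z,\C^\times)$. The geometric Langlands equivalence $\bL$ of \cite{GLC1,GLC2,GLC5} attaches to $\sigma$ a cuspidal perverse Hecke eigensheaf $\cF_\sigma$, whose period is
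\[
\Per(\cF_\sigma)=R\Gamma_c(\Bun_K,i^*\cF_\sigma)[d_K-d_G].
\]
Our main result is the following.

\begin{thm}{(See Theorems \ref{thm: concentration} and \ref{thm: rank})}\label{thm: main}
Let $\theta$ be split. For every irreducible local system $\sigma$, the complex $\Per(\cF_\sigma)$ is concentrated in degree zero, and
\[
\dim \Per(\cF_\sigma)=\begin{cases}|Z[2]|\cdot 2^{(2g-2)\dim G}&\text{if }w(\sigma)\in 2\pi_1(G^\vee),\\ 0&\text{otherwise.}\end{cases}
\]
The first number is the number of points in a general fiber of $h$. Up to a shift, $\bL(\cP)|_{\LS^\irr}$ is a vector bundle with these ranks.
\end{thm}

For $\SL_2$ this is the toric period, which is understood through work of Lysenko \cite{Lys} and Feng--Wang \cite{FW}. We know of no earlier case in which $G$ has a simple factor of higher rank. The closest earlier result is that of Chen and Wang \cite{CW}, who prove that the Gross--Prasad period sheaf is a vector bundle of the predicted rank on the neutral component of $\LS^\irr$. They obtain local freeness from the Plancherel algebra of that pair, and they find the rank by degenerating the eigensheaves of opers to a relative Hitchin fibration. Our computation of the rank follows theirs, with Weyl modules inserted to reach every component. Our proof of concentration is different, and it uses no description of a relative Satake category.

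The proof bounds the period from above and then shows that it is self-dual. The upper bound comes from a local statement. Kostant and Rallis \cite{KR} proved that $\C[\fp]$ is free over its invariants. We prove an analogue for the affine algebra $\widehat\fg$ at the critical level, with the Feigin--Frenkel center in place of the invariants.

\begin{thm}{(See Theorem \ref{thm: local})}\label{thm: local intro}
Let $H\subset G$ be a connected reductive subgroup whose Lie algebra $\fh$ is orthogonal to some Cartan subalgebra of $\fg$. Let $\bV^\lambda$ be a Weyl module at the critical level, with simple graded quotient $L^\lambda$. As an $\widehat\fh$-module, $\bV^\lambda$ is a direct sum of copies of $L^\lambda$. Both modules are free over $U(t^{-1}\fh[t^{-1}])$ and injective as representations of $H[[t]]$.
\end{thm}

Equivalently, $\bV^\lambda/t^{-1}\fh[t^{-1}]\bV^\lambda$ is free over the image of the center. The proof lifts the center to the commutant of $\widehat\fh$ at nearby levels. The idea of extracting derivations of the center from a variation of the level is taken from \cite{BD} and from the exactness theorem of Frenkel and Gaitsgory \cite{FG04}. To pass from Theorem \ref{thm: local intro} to periods we use chiral homology, Teleman's vanishing theorem \cite{Tel}, and weight estimates in the style of Teleman and Woodward \cite{TW}.

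The duality holds for all symmetric pairs.

\begin{thm}{(See Theorem \ref{thm: duality})}
For any involution $\theta$ and any irreducible $\sigma$, the complex $\Per(\cF_\sigma)$ is finite dimensional and is dual to $\Per(\bD\cF_\sigma)$, where $\bD$ is Verdier duality.
\end{thm}

For the diagonal pair, the underlying comparison of $i_!\C$ with $i_*\C$ is due to Gaitsgory \cite{Gai}.

We do not identify the vector bundle of Theorem \ref{thm: main} beyond its rank, and we work only over $\C$. In the last section we spell out the result for $(\SL_n,\SO_n)$.

\section{Background on Split Pairs and Eigensheaves}

Except in Sections \ref{sec: local} and \ref{sec: duality}, the involution $\theta$ is split. We write $r$ for the rank of $G$. For a representation $W$ of $K$, we write $R\Gamma(W)$ for the perfect complex $E\mapsto R\Gamma(C,W_E)$ on $\Bun_K$.

\subsection{Two Inequalities}

We recall some facts from \cite{KR}; see also \cite[Section 2]{HM}. For any involution of a reductive Lie algebra, with Cartan subspace $\fa\subset\fp$, one has
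\begin{equation}\label{eqn: dims}
\dim\fp-\dim\fk=\dim\fa-\dim\mathfrak c_\fk(\fa).
\end{equation}
In the split case this difference is $r$, the space $\fp$ contains a regular nilpotent element $e$ of $\fg$, and $\ad e$ is injective on $\fk$.

Fix a maximal torus $T_K$ of $K$. Sums over $\alpha$ and $\beta$ will run over the weights of $T_K$ on $\fk$ and on $\fp$ respectively, with multiplicities.

\begin{lem}\label{lem: inequalities}
Let $\xi$ be a nonzero real cocharacter of $T_K$.
\begin{enumerate}[(a)]
\item We have $\sum|\beta(\xi)|>\sum|\alpha(\xi)|$.
\item We have $\sum\beta(\xi)^2\geq\sum\alpha(\xi)^2$, with strict inequality if $\xi$ is central in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The Borel subalgebra $\mathfrak b$ containing $e$ is $\theta$-stable, and we may assume that it contains $\mathrm{Lie}(T_K)$. Let $\rho$ and $\rho_K$ be the resulting half sums of positive roots of $G$ and $K$, and put $\delta=\rho-2\rho_K$ on $T_K$. A positive coroot of $K$ is either $\gamma^\vee$, for a root $\gamma$ whose root space lies in $\fk$, or a positive integer multiple of $\gamma^\vee+\theta\gamma^\vee$. In the first case $\gamma$ is not simple, because $e\in\fp$. Hence $\rho\geq2$ on all positive coroots of $K$, and $\delta$ is dominant for $K$.

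Both sides of (a) are even and Weyl invariant. We may therefore assume that $\xi$ is dominant for $K$ and that $\delta$ is nonnegative on the central part of $\xi$. Then
\[
\sum|\beta(\xi)|\ \geq\ 4(\rho-\rho_K)(\xi)\ \geq\ 4\rho_K(\xi)=\sum|\alpha(\xi)|.
\]
Suppose that equality holds. Then $\xi$ has nonnegative eigenvalues on $\fp\cap\mathfrak b$, so $\ad e$ embeds $\fk_{\geq c}$ in $\fp_{\geq c}$ for every $c>0$. Here subscripts refer to eigenvalues of $\xi$. Integrating over $c$, we see that equality forces $\dim\fk_c=\dim\fp_c$ for all $c\neq0$, and hence $\dim\fp_0-\dim\fk_0=r$. This contradicts \eqref{eqn: dims} for the Lie algebra $\fg_0$, which has rank $r$ and contains the central element $\xi\in\fk_0$.

(b) The form $\tr_\fp(xy)-\tr_\fk(xy)$ is invariant, and it is positive on central cocharacters by (a). On a simple factor of $\fk$ it suffices to test it on the coroot $\xi$ of the highest root. Then
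\[
\sum\beta(\xi)^2\geq\sum|\beta(\xi)|>\sum|\alpha(\xi)|=\sum\alpha(\xi)^2-4.
\]
The Killing norm of an element of a coroot lattice is divisible by $4$. Applying this to $\fk$ and to $\fg$ shows that both sums of squares are divisible by $4$, which proves (b).
\end{proof}

\subsection{The Degree of the Hitchin Fibration}

We give $\cM$ its natural derived structure. It is then quasi-smooth, and it is the relative spectrum of $\Sym(R\Gamma(\fp)[1])$ over $\Bun_K$. Put
\[
N=|Z[2]|\cdot2^{2d_G}.
\]
The following is the stack version of the description in \cite{Sch}.

\begin{prop}\label{prop: degree}
A general fiber of $h$ is a disjoint union of $N$ copies of the classifying stack of $Z[2]$.
\end{prop}

\begin{proof}
A general Hitchin fiber for $G$ is a torsor under the Picard stack $\mathfrak P$ of torsors under the regular centralizer. As $G$ is simply connected, $\mathfrak P$ is a $Z$-gerbe over an abelian variety of dimension $d_G$ \cite{DP,Ngo}. Trivialize the torsor by the section of \cite{Hit}, which comes from $\cM$.

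The involution $(E,\varphi)\mapsto(\theta E,-\theta\varphi)$ inverts the regular centralizer, since the centralizer of a regular semisimple element of $\fp$ is a $\theta$-split torus. Its fixed point stack is therefore the kernel of multiplication by $2$ on $\mathfrak P$. This kernel is reduced and has $|Z/Z^2|\cdot2^{2d_G}=N$ points, each with automorphism group $Z[2]$.

A fixed point carries a reduction to a pure inner form of $K$, whose class can be read off at any point of $C$. At a general point the class comes from $H^1(\langle\theta\rangle,A)=A/A^2=1$, for a $\theta$-split maximal torus $A$. So the fixed point stack is the fiber of $h$.
\end{proof}

\subsection{Weyl Modules and Opers}

For a dominant weight $\lambda$, let $\bV^\lambda=\Ind_{\fg[[t]]}^{\widehat\fg}V_\lambda$ be the Weyl module at the critical level, and put $\bV=\bV^0$. These modules are graded by \emph{energy}: the space $V_\lambda$ has energy $0$, and $xt^n$ lowers energy by $n$.

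The center of the vertex algebra $\bV$ is freely generated, as a differential algebra, by quasi-primary vectors $S_1,\dots,S_r$ of energies $e_1,\dots,e_r$. Their symbols are basic invariants $f_j\in\Sym^{e_j}(\fg)^G$. We write $S_{j,n}$ for the Fourier mode of $S_j$ that lowers energy by $n$.

\begin{thm}{(\cite{Fre,FG09,FG10})}\label{thm: FG}
\begin{enumerate}[(a)]
\item The $S_{j,n}$ are coordinates on the space of $G^\vee$-opers on the punctured disc. Their Poisson bracket, defined by varying the level, is the Drinfeld--Sokolov bracket.
\item They act on $\bV^\lambda$ through the ring $\fz_\lambda$ of functions on the scheme $\Op^\lambda$ of monodromy-free opers of type $\lambda$. This is a polynomial ring on generators of positive energy.
\item The module $\bV^\lambda$ is free over $\fz_\lambda$. If $\fm_\lambda$ is the graded maximal ideal, then $L^\lambda=\bV^\lambda/\fm_\lambda\bV^\lambda$ is simple.
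\end{enumerate}
\end{thm}

In global statements, $\lambda$ is a collection of dominant weights attached to a finite nonempty set $x\subset C$, and $V_\lambda$, $\bV^\lambda$, $\fz_\lambda$ denote the tensor products over $x$. Opers on $C\setminus x$ that are monodromy-free of type $\lambda$ at $x$ form a quasi-smooth affine derived scheme $\Op^\lambda(C)$. It has a map $p$ to the stack $\LS$ of $G^\vee$-local systems.

We call $\lambda$ \emph{small} if $x$ is a single point and $\lambda$ is minuscule or zero on each simple factor. Every character of $Z$ is the restriction of a small $\lambda$.

\subsection{Localization and the Langlands Equivalence}\label{subsec: langlands}

We use left $D$-modules with their usual $t$-structure, and we identify regular holonomic modules with perverse sheaves. The $\cO$-module pullback is $i^\dagger=i^![d_G-d_K]$. For a quasi-compact open $U\subset\Bun_K$, let $\DR(U,-)$ be renormalized de Rham cohomology \cite{DG13}. It preserves colimits and sends an induced module $\cD\otimes\cW$ to $R\Gamma(U,\omega_{\Bun_K}\otimes\cW)$.

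For a finite set $y\subset C$, let $O_y$ and $F_y$ be the rings of functions on its formal and punctured formal neighborhoods. A representation $W$ of $G(O_y)$ or $K(O_y)$ gives a sheaf $\ul W$ on $\Bun_G$ or $\Bun_K$. Let $\KL(K)_y$ be the derived category of $K(O_y)$-integrable $\widehat\fk$-modules, at the level restricted from the critical level of $\widehat\fg$. We use the version that is compactly generated by the modules $\Ind W$ with $W$ finite dimensional. It is monadic over representations of $K(O_y)$.

We use the localization functors of \cite{BD,GLC2}, untwisted by the square root of $\omega_{\Bun_G}$. Thus
\[
\Loc_G(\Ind W)=\cD\otimes\omega_{\Bun_G}^{-1/2}\otimes\ul W,\qquad
\Loc_K(\Ind W)=\cD\otimes i^*\omega_{\Bun_G}^{-1/2}\otimes\ul W.
\]
In particular,
\begin{equation}\label{eqn: DR of Ind}
\DR(U,\Loc_K\Ind W)=R\Gamma(U,\cL\otimes\ul W),\qquad\text{where }\ \cL=\omega_{\Bun_K}\otimes i^*\omega_{\Bun_G}^{-1/2}.
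\end{equation}

Let $\bL\colon D\text{-mod}(\Bun_G)\to\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS)$ be the geometric Langlands equivalence \cite{GLC5}. For $\sigma\colon\mathrm{pt}\to\LS^\irr$ we put $\cF_\sigma=\bL^{-1}(\sigma_*\C)$. We shift $\bL$ so that the eigensheaves of regular opers constructed in \cite{BD} lie in degree zero. We use the following known facts.

\begin{enumerate}[(L1)]
\item The open substack $\LS^\irr$ is smooth and Deligne--Mumford of dimension $2d_G$, and its points are closed in $\LS$. Its connected components are the fibers of $w$ \cite{Li}.
\item The object $\cF_\sigma$ is compact, cuspidal, regular holonomic and in degree zero \cite{GLC1,FR}. Its Verdier dual is $\cF_{\sigma'}$, where $\sigma'$ is the twist of $\sigma$ by the Chevalley involution. It is both the $!$- and the $*$-extension of its restriction to a quasi-compact open substack \cite{DG16}.
\item There is an isomorphism $\bL(\Loc_G\bV^\lambda)\simeq p_*\cO_{\Op^\lambda(C)}$ compatible with the action of $\fz_\lambda$. This is the main theorem of \cite{GLC2} combined with \cite{FG10}.
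\item Every irreducible $\sigma$ lies in the image of $\Op^\lambda(C)$ for some $x$ and $\lambda$ \cite{Ari}.
\item Let $\cF$ be holonomic, in degree zero, with nilpotent singular support. Then $R\Gamma(\LS,\bL\cF)$ lies in degree zero. Its dimension is the multiplicity, in the characteristic cycle of $\cF$, of the component of the nilpotent cone that meets the Kostant section \cite{FR}.
\end{enumerate}

Renormalized and ordinary de Rham cohomology agree after tensoring with a compact object \cite{DG13}. So (L2) and the projection formula give, for all large $U$,
\begin{equation}\label{eqn: DR is period}
\DR(U,i^\dagger\cF_\sigma)=R\Gamma(\Bun_K,i^!\cF_\sigma)[d_G-d_K].
\end{equation}

\section{Restriction of Weyl Modules at the Critical Level}\label{sec: local}

In this section $H\subset G$ is connected and reductive, and $\fh$ is orthogonal to a Cartan subalgebra $\fa$ of $\fg$. Put $\fh_+=t\fh[t]$ and $\fh_-=t^{-1}\fh[t^{-1}]$.

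\subsection{Derivations from the Level}

Let $\bV^\lambda_\hbar$ be the Weyl module over $\C[[\hbar]]$ whose level is $-\frac12+\hbar$ times the Killing form. Choose a homogeneous lift $\wt S_j\in\bV_\hbar$ of $S_j$. For $n>0$ the mode $S_{j,n}$ kills $\bV^\lambda$, so
\[
D_{j,n}=\hbar^{-1}\wt S_{j,n}\bmod\hbar
\]
is an operator on $\bV^\lambda$ that lowers energy by $n$. For $z\in\fz_\lambda$, the commutator $[D_{j,n},z]$ is the Poisson bracket $\{S_{j,n},z\}\in\fz_\lambda$. It vanishes if $z$ has energy less than $n$, and it is a scalar if $z$ has energy $n$.

\begin{lem}\label{lem: poisson}
\begin{enumerate}[(a)]
\item If $z\in\fm_\lambda\setminus\fm_\lambda^2$ has energy $n$, then $[D_{j,n},z]\neq0$ for some $j$.
\item If $\lambda=0$ and $e_j\neq e_k$, then $[D_{j,n},S_{k,-n}]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\nabla$ be the oper defined by $\fm_\lambda$, and choose a tangent vector $v$ to $\Op^\lambda$ at $\nabla$ with $v(z)\neq0$. A first order deformation of a regular connection on the disc is trivial. So $v$ is represented by $\nabla\eta$ for some $\eta\in\fg^\vee((t))$. By the definition of Drinfeld--Sokolov reduction, the residue pairing with $\eta$ is a covector on the space of opers, and its Hamiltonian vector is $\pm v$. Hence some $\{S_{j,m},z\}$ is nonzero at $\nabla$. Homogeneity forces $m=n$.

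(b) The M\"obius algebra $\mathfrak{sl}_2$ fixes $\nabla$ and preserves the bracket. The modes of the quasi-primary vector $S_j$ span an $\mathfrak{sl}_2$-module on which the Casimir acts by $e_j(e_j-1)$. An invariant pairing between modules with different Casimir eigenvalues is zero.
\end{proof}

We say that $S_j$ \emph{lifts} if $\wt S_j$ can be chosen to be killed by $\fh[t]$. For such a choice the operators $D_{j,n}$ commute with $\widehat\fh$.

\begin{lem}\label{lem: section}
Let $J=\{1,\dots,r\}$, or let $\lambda=0$ and $J=\{j: e_j<e\}$ for some $e$. Let $\fm_J\subset\fz_\lambda$ be the ideal generated by the $S_{j,-n}$ with $j\in J$ and $n>0$. If $S_j$ lifts for all $j\in J$, then $\bV^\lambda\to\bV^\lambda/\fm_J\bV^\lambda$ has a graded $\widehat\fh$-linear section.
\end{lem}

\begin{proof}
Choose minimal homogeneous generators $z_1,z_2,\dots$ of $\fm_J$, with energies $n_1\leq n_2\leq\cdots$. By Lemma \ref{lem: poisson} there are linear combinations $D_a$ of the $D_{j,n_a}$, with $j\in J$, such that $[D_a,z_b]=\delta_{ab}$ whenever $n_b\leq n_a$. Put
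\[
\pi_a=\sum_{k\geq0}\frac{(-z_a)^kD_a^k}{k!},\qquad \pi=\pi_1\pi_2\pi_3\cdots.
\]
The sums and the product are finite on each energy space, and $\pi$ commutes with $\widehat\fh$. We have $\pi_bz_b=0$, and $\pi_a$ commutes with $z_b$ for $a>b$. So $\pi$ kills $\fm_J\bV^\lambda$. As $\pi$ is the identity modulo $\fm_J\bV^\lambda$, it induces the required section.
\end{proof}

\subsection{Lifting the Center}

We take graded duals with respect to the anti-involution $xt^n\mapsto-xt^{-n}$. The graded dual of $L^\lambda$ is $L^{\lambda^*}$, where $V_{\lambda^*}=V_\lambda^*$. In particular $L=L^0$ is self-dual, so in each energy $e$ we have
\begin{equation}\label{eqn: self dual}
H^1(\fh_+,L)_e\simeq H_1(\fh_-,L)_e^*.
\end{equation}

\begin{prop}\label{prop: lifts}
Every $S_j$ lifts.
\end{prop}

\begin{proof}
We use induction on $e=e_j$. Let $J=\{k:e_k<e\}$ and $\bV'=\bV/\fm_J\bV$. The module $\bV$ is free over $U(\fh_-)$ by the Poincar\'e--Birkhoff--Witt theorem. By the induction hypothesis and Lemma \ref{lem: section}, $\bV'$ is a direct summand of it, so $H_1(\fh_-,\bV')=0$. If $Q$ is the kernel of $\bV'\to L$, it follows that
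\[
H_1(\fh_-,L)=\ker\big(Q/\fh_-Q\to\bV'/\fh_-\bV'\big).
\]
The module $Q$ vanishes in energy below $e$. In energy $e$ it is spanned by the $S_k$ with $e_k=e$.

Suppose that a combination $\sum c_kS_k$ of these vectors lies in $\fm_J\bV+\fh_-\bV$. Take symbols in $\Sym^e\fg$ and restrict them to $\fa$ by means of the Killing form. Elements of $\fh$ restrict to zero. So $\sum c_kf_k$ lies in the ideal of $\C[\fa]$ generated by the basic invariants of lower degree. The $f_k|_\fa$ form a regular sequence, and therefore all $c_k$ vanish.

Thus $H_1(\fh_-,L)$ vanishes in energy at most $e$. By \eqref{eqn: self dual}, so does $H^1(\fh_+,L)$. The $\fm_0$-adic filtration of $\bV$ is finite in each energy, and its quotients are sums of copies of $L$ with energy shifted upward. Hence $H^1(\fh_+,\bV)_e=0$.

This group contains the obstruction to lifting an $\fh_+$-invariant vector of energy $e$ from $\bV_\hbar/\hbar^m$ to $\bV_\hbar/\hbar^{m+1}$. So $S_j$ has an $\fh_+$-invariant lift to $\bV_\hbar$. Its projection to the $H$-invariants is a lift killed by $\fh[t]$.
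\end{proof}

\begin{thm}\label{thm: local}
For every dominant $\lambda$ there is an isomorphism $\bV^\lambda\simeq\fz_\lambda\otimes L^\lambda$, linear over $\fz_\lambda$ and $\widehat\fh$. The modules $L^\lambda$ and $\bV^\lambda$ are free over $U(\fh_-)$ and injective as representations of $H[[t]]$.
\end{thm}

\begin{proof}
Proposition \ref{prop: lifts} and Lemma \ref{lem: section} give an $\widehat\fh$-linear section $L^\lambda\to\bV^\lambda$. The induced map $\fz_\lambda\otimes L^\lambda\to\bV^\lambda$ is an isomorphism, by Theorem \ref{thm: FG}(c) and the graded Nakayama lemma.

A graded summand of a free $U(\fh_-)$-module is free. Since $H$ is reductive, $L^{\lambda^*}\simeq U(\fh_-)\otimes W$ for a graded representation $W$ of $H$. Dualizing, $L^\lambda$ is the representation of $H[[t]]$ coinduced from the graded dual of $W$. It is therefore injective, and so is the direct sum $\bV^\lambda$.
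\end{proof}

\section{The Half-Canonical Bundle}

We return to the split pair. The line bundle $\cL$ of \eqref{eqn: DR of Ind} satisfies $\cL^2=\det R\Gamma(\fk)\otimes\det R\Gamma(\fp)^{-1}$, so its pullback to $\cM$ is a square root of the canonical bundle. This section contains three vanishing statements for $\cL$.

\subsection{Weights}

Let $\xi$ be a rational cocharacter of $K$, with eigenspaces $\fk_j$ and $\fp_j$. Let $E$ be a $K$-bundle induced from the centralizer of $\xi$, so that $\xi$ acts on the fiber at $E$ of any sheaf on $\Bun_K$. Put
\[
a_\fk=\sum_{j>0}j\deg(\fk_j)_E,\qquad b_\fk=(g-1)\sum_{j>0}j\dim\fk_j,
\]
and define $a_\fp$ and $b_\fp$ in the same way. By Riemann--Roch, the weights of $\xi$ on
\[
\cL,\qquad \det R\Gamma(\fk_{<0})^{-1},\qquad\det R\Gamma(\fp_{>0})
\]
are $a_\fk-a_\fp$, $-a_\fk-b_\fk$ and $a_\fp-b_\fp$. The degrees cancel in the sum. Hence the line
\begin{equation}\label{eqn: weight}
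\cL\otimes\det R\Gamma(\fk_{<0})^{-1}\otimes\det R\Gamma(\fp_{>0})\quad\text{has weight}\quad-(2g-2)\rho(\xi),
\end{equation}
where $\rho$ is taken for a chamber of $G$ containing $\xi$. If $\lambda$ is small, the weights of $\xi$ on $V_\lambda$ are at most $\rho(\xi)$. So for $\xi\neq0$ the weights remain negative after tensoring \eqref{eqn: weight} with $\ul{V_\lambda}$.

\subsection{Unstable Bundles}

Let $\cZ_\mu\subset\Bun_K$ be the Harder--Narasimhan stratum of slope $\mu$, a dominant rational cocharacter of $T_K$. Let $\cB_\mu\to\cZ_\mu$ be the stack of semistable bundles of slope $\mu$ for the centralizer of $\mu$. For the Killing norm of $\fg$, the union $U_R$ of the strata with $|\mu|\leq R$ is open and quasi-compact.

Let $\fn$ and $\fn^-$ be the sums of the positive and of the negative eigenspaces of $\mu$ in $\fk$. The normal bundle of $\cZ_\mu$ restricts to $\nu=R\Gamma(\fn^-)[1]$ on $\cB_\mu$, and it has rank
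\[
c_\mu=\sum_{\alpha(\mu)>0}\big(\alpha(\mu)+g-1\big).
\]
For a perfect complex $\cW$, the local cohomology $R\Gamma_{\cZ_\mu}(\cL\otimes\cW)$ has an exhaustive filtration with pieces
\begin{equation}\label{eqn: pieces}
R\Gamma\Big(\cB_\mu,\ \cL\otimes\cW\otimes\det\nu\otimes\Sym^k\nu\otimes\Sym^l\big((R\Gamma(\fn)[1])^\vee\big)\Big)[-c_\mu],\qquad k,l\geq0;
\end{equation}
see \cite[Section 1]{TW}. For each $k$, only finitely many $l$ contribute. Only the part of the coefficient that is invariant under the center of the centralizer of $\mu$ has cohomology.

Put $\cW_m=\ul{V_\lambda}\otimes\Sym^m(R\Gamma(\fp)[1])$.

\begin{lem}\label{lem: strata}
\begin{enumerate}[(a)]
\item For each $M$ there is an $R$ with the following property. If $|\mu|>R$ and the weights of $\mu$ on $\cW|_{\cB_\mu}$ are at most $M|\mu|$, then $R\Gamma_{\cZ_\mu}(\cL\otimes\cW)=0$.
\item For each $\lambda$ there are $c$ and $\epsilon>0$ such that $R\Gamma_{\cZ_\mu}(\cL\otimes\cW_m)$ lies in degrees at most $c-\epsilon|\mu|$, for all $\mu$ and $m$.
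\item If $\lambda$ is small and $|\mu|$ is large, then $R\Gamma_{\cZ_\mu}(\cL\otimes\cW_m)=0$ for all $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take $\xi=\mu$. The weight of $\cL\otimes\det\nu$ is at most $-a_\fp=-\frac12\sum\beta(\mu)^2$, which is a negative definite function of $\mu$. The two symmetric powers in \eqref{eqn: pieces} have nonpositive weights.

(b) Below, ``bounded'' means bounded independently of $\mu$, $m$, $k$ and $l$. The centralizer of $T_K$ in $G$ is a maximal torus. Choose a $\theta$-stable chamber for it whose closure contains $\mu$. Let $\xi$ be the sum of the fundamental coweights of those simple roots $\gamma$ with $\gamma(\mu)>2g-2$. Then $\xi$ is a rational cocharacter of $T_K$, it is central in the centralizer of $\mu$, and it ranges over a finite set. Roots that are positive on $\xi$ exceed $2g-2$ on $\mu$. Roots that vanish on $\xi$ are bounded on $\mu$.

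Decompose the coefficient in \eqref{eqn: pieces} by eigenvalues of $\xi$. On $\cB_\mu$ the bundles $\fk_{>0}$ and $\fp_{>0}$ have no $H^1$. Let $a$ be the rank of $H^0(\fp_{>0})$. The part $\fp_{>0}$ contributes the factors
\[
\Lambda^{a-u}H^0(\fp_{>0})[a-u]=\det R\Gamma(\fp_{>0})\otimes\Lambda^uH^0(\fp_{>0})^\vee[a-u].
\]
The part $\fk_{>0}$ of $\fn$ contributes the factors $\Lambda^vH^0(\fk_{>0})^\vee[-v]$. The factors coming from $\fp_{\leq0}$ and from $\Sym^k\nu$ have weights $\leq0$ and lie in degrees $\leq0$. The factor coming from $\fn\cap\fk_0$ has weight zero, and its degrees are bounded above because $h^0(\fn\cap\fk_0)$ is bounded.

The line $\det\nu$ has the same weight as $\det R\Gamma(\fk_{<0})^{-1}$. By \eqref{eqn: weight}, a term can therefore have invariants only if $u+v$ is at most the largest weight of $\xi$ on $V_\lambda$, which is bounded. The cohomological dimension of $\cB_\mu$ is at most the dimension of its good moduli space, which is also bounded. So \eqref{eqn: pieces} lies in degrees at most
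\[
c_\mu-a+O(1)=\tfrac12\sum|\alpha(\mu)|-\tfrac12\sum|\beta(\mu)|+O(1).
\]
Now apply Lemma \ref{lem: inequalities}(a).

(c) For large $|\mu|$ we have $\xi\neq0$. If $\lambda$ is small, all weights of $\xi$ in the proof of (b) are then negative.
\end{proof}

\subsection{Injective Coefficients}

\begin{prop}\label{prop: teleman}
Let $y\subset C$ be finite and nonempty, and let $W$ be an injective representation of $K(O_y)$. Then
\[
\colim_{W'}H^q(\Bun_K,\cL\otimes\ul{W'})=0\qquad(q>0),
\]
where $W'$ runs over the finite dimensional subrepresentations of $W$.
\end{prop}

\begin{proof}
We may take for $W$ the ring of functions on $K(O_y)$. By Lemma \ref{lem: strata}(a), only finitely many components of $\Bun_K$ contribute for each $W'$. So we must show that $\cL$ has no higher cohomology on any component of the scheme $\Bun_K^\infty$ of bundles with full level structure along $y$.

The level of $\cL$ is $\frac12(\tr_\fp-\tr_\fk)$. By Lemma \ref{lem: inequalities}(b), it is nonnegative on simple factors and positive on the center. We prove the vanishing for all line bundles of this level.

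The group $K(F_y)$ permutes the components transitively and preserves levels, so it suffices to treat the neutral component. Write $\wt K\to K$ for an isogeny from a product of a torus and simply connected simple groups. It induces a finite \'etale cover of neutral components. Line bundles on the product are external products, so we may treat the factors separately.

For the torus, the cohomology is filtered by the cohomology of ample line bundles on an abelian variety. For a simple factor, the statement is Teleman's Borel--Weil--Bott theorem \cite{Tel}. We recall how it follows from his vanishing theorem, which says that $H^{>0}(\Bun,\cL\otimes\ul V)=0$ when $V$ is a product of irreducible representations whose highest weights are integrable at the given level. Each $H^q(\Bun^\infty,\cL)$ is a sum of integrable highest weight modules. The tensor product of such a module with $V$ has no higher cohomology for the arc group. So $H^q(\Bun,\cL\otimes\ul V)$ is the multiplicity space in $H^q(\Bun^\infty,\cL)$ of the integrable module with top $V^*$.
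\end{proof}

\subsection{The Direct Image on the Hitchin Base}

\begin{prop}\label{prop: perfect}
Let $\lambda$ be small and $R$ large. Then $\bigoplus_mR\Gamma(U_R,\cL\otimes\cW_m)$ is a perfect complex of $\C[\cA]$-modules. Its rank is $N\dim V_\lambda$ if $\lambda$ is trivial on $Z[2]$, and zero otherwise.
\end{prop}

\begin{proof}
By Lemma \ref{lem: strata}(c), the $m$th summand is the weight $m$ part of $R\Gamma(\cM,\cL\otimes\ul{V_\lambda})$ for the scaling action. The Harder--Narasimhan filtration of Higgs bundles gives a scaling invariant $\Theta$-stratification of $\cM$. Its semistable locus $\cM^{ss}$ is of finite type and has a good moduli space that is proper over $\cA$ \cite{HLH,Schm}.

An unstable stratum $\cS$ is attached to a cocharacter $\xi\neq0$. Its normal complex restricts on its center to
\[
\nu_\cS=R\Gamma(\fk_{<0}\to\fp_{<0}\otimes\Omega)[1].
\]
The local cohomology of $\cL\otimes\ul{V_\lambda}$ along $\cS$ is filtered by shifts of
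\[
R\Gamma(\cS,\cL\otimes\ul{V_\lambda}\otimes\det\nu_\cS\otimes\Sym^k\nu_\cS),
\]
and a perfect complex on $\cS$ with negative weights has no cohomology \cite{HL15,HL20}. By Serre duality, $\cL\otimes\det\nu_\cS$ is the line \eqref{eqn: weight}. So all these terms vanish.

Our complex is therefore $R\Gamma(\cM^{ss},\cL\otimes\ul{V_\lambda})$, which is bounded and finitely generated over $\C[\cA]$. A general fiber of $h$ is semistable and is described by Proposition \ref{prop: degree}. The group $Z[2]$ acts trivially on $\omega_{\Bun_K}$. It also acts trivially on every line bundle on the connected stack $\Bun_G$, as one sees at the trivial bundle. Hence it acts on $\cL\otimes\ul{V_\lambda}$ through $\lambda$, and this gives the rank.
\end{proof}

\section{Periods of Localized Weyl Modules}

The goal of this section is the following bound. We fix $x$ and $\lambda$, which need not be small.

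\begin{thm}\label{thm: upper bound}
For all large $R$, the complex $\DR(U_R,i^\dagger\Loc_G\bV^\lambda)$ lies in degrees $\leq0$.
\end{thm}

\subsection{Integration over the Ran Space}

A sheaf $\cE$ on the Ran space is a family of complexes of left $D$-modules $\cE_I$ on $C^I$, for nonempty finite sets $I$, compatible with $\cO$-module pullback to diagonals. It is \emph{unital} if it has compatible maps $\cE_y\to\cE_{y'}$ for $y\subset y'$. We put
\[
\int\cE=\colim_IR\Gamma(C^I,\Omega^\bullet\otimes\cE_I)[2|I|].
\]
We use two standard facts \cite[Section 4.3]{BD04}, \cite{GLC2}. The Ran space is homologically contractible, and $\int$ commutes with tensor products of unital sheaves.

From now on we adjoin the fixed points to every configuration, so that $O_y$ and $F_y$ refer to $x\cup y$. For a $K$-bundle $E$, put $\fp_\out=\Gamma(C\setminus(x\cup y),\fp_E)$, and define $\fk_\out$ and $\fg_\out$ likewise.

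\begin{lem}\label{lem: ran}
\begin{enumerate}[(a)]
\item We have $\int\fp_\out=0$.
\item If all derived geometric fibers of the $\cE_I$ lie in degrees $\leq0$, then so does $\int\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The integral is the cohomology of $\fp_E$ tensored with a quasi-coherent complex on $C\setminus x$. The fiber of that complex at a geometric point $c$ is the homology of the Ran space relative to the locus of configurations containing $c$. Both spaces are homologically contractible.

(b) Let $n=|I|$. The local cohomology of $\Omega^q\otimes\cE_I$ at a point of codimension $k$ lies in degrees $\leq k$. By the Cousin filtration, $R\Gamma(C^I,\Omega^q\otimes\cE_I)$ lies in degrees $\leq n$. Since $q\leq n$, every term of the colimit lies in degrees $\leq0$.
\end{proof}

\subsection{Restriction to $\Bun_K$}

Let $\bV_y$ be the critical level module for $\fg(F_y)$ induced from $V_\lambda$, on which $\fg(O_y)$ acts by evaluation at $x$. These modules form a unital sheaf on the Ran space. At a geometric point, $\bV_y$ is the tensor product of $\bV^\lambda$ with one copy of $\bV$ for each distinct point of $y\setminus x$.

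Let $\bV_{y,m}$ be the $\widehat\fk$-submodule generated by the $m$th step of the Poincar\'e--Birkhoff--Witt filtration. Then
\begin{equation}\label{eqn: gr}
\bV_{y,m}/\bV_{y,m-1}=\Ind\big(V_\lambda\otimes\Sym^m(\fp\otimes F_y/O_y)\big).
\end{equation}
Put $\cN_m=\int\Loc_K\bV_{y,m}$. The next statement is a filtered form of the compatibility of localization with restriction in \cite{GLC2}. We include the short argument.

\begin{prop}\label{prop: ran}
We have $\colim_m\cN_m\simeq i^\dagger\Loc_G\bV^\lambda$ and
\[
\DR(U_R,\cN_m/\cN_{m-1})\simeq R\Gamma(U_R,\cL\otimes\cW_m).
\]
\end{prop}

\begin{proof}
There is an exact triangle $\fp_\out\to\fp_E\otimes F_y/O_y\to R\Gamma(\fp)[1]$. By Lemma \ref{lem: ran}(a) and compatibility with tensor products,
\[
\int\Sym^m(\fp_E\otimes F_y/O_y)=\Sym^m(R\Gamma(\fp)[1]).
\]
Together with \eqref{eqn: gr} and \eqref{eqn: DR of Ind}, this gives the second isomorphism.

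Localization is unchanged by inserting vacuum modules, so there is a natural map $\Loc_K\bV_y\to i^\dagger\Loc_G\bV_y=i^\dagger\Loc_G\bV^\lambda$. On underlying $\cO$-modules, and up to the twist by $\omega_{\Bun_G}^{-1/2}$, it is the map of Lie algebra chains
\[
C_\bullet(\fk_\out,\bV_y)\to C_\bullet(\fg_\out,\bV_y).
\]
Its cone has an exhaustive filtration by unital sheaves whose graded pieces each contain a tensor factor $\Lambda^j\fp_\out$ with $j>0$. So the integral of the cone is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: upper bound}]
For fixed $m$, the weights of $T_K$ on the representations in \eqref{eqn: gr} are bounded independently of $y$. By Lemma \ref{lem: strata}(a), the sheaf $y\mapsto\DR(U_R,\Loc_K\bV_{y,m})$ is therefore independent of $R$ once $R$ is large in terms of $m$. Let $\Psi_m$ be this stable value, and put $\Psi=\colim_m\Psi_m$.

We first show that the fiber of $\Psi$ at a geometric point $y$ lies in degrees $\leq0$. After an extension of the ground field, we may regard $y$ as a set of closed points. For a compact object $Q$ of $\KL(K)_y$, the system $\DR(U_R,\Loc_KQ)$ is eventually constant, again by Lemma \ref{lem: strata}(a). Let $\psi$ be the colimit preserving extension of its stable value to all of $\KL(K)_y$. By \eqref{eqn: gr}, the fiber of $\Psi$ is $\psi(\bV_y)$.

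By Proposition \ref{prop: teleman}, $\psi(\Ind W)$ lies in degree zero whenever $W$ is injective. By Theorem \ref{thm: local}, the restriction $\Res\bV_y$ to $K(O_y)$ is injective. If $W$ is injective, then so is $\Res\Ind W$, because it is filtered by the injective representations $\Sym^k(\fk\otimes F_y/O_y)\otimes W$. Thus $\psi$ sends each term of the bar resolution
\[
\bV_y\simeq\big|\Ind(\Res\Ind)^\bullet\Res\bV_y\big|
\]
to degree zero. So $\psi(\bV_y)$ lies in degrees $\leq0$. By Lemma \ref{lem: ran}(b), so does $\int\Psi$.

Now fix $R$ with $c-\epsilon R\leq0$, in the notation of Lemma \ref{lem: strata}(b). By Proposition \ref{prop: ran}, the fiber of the restriction map
\[
\int\Psi_m\to\DR(U_R,\cN_m)
\]
is a finite extension of complexes $R\Gamma_{\cZ_\mu}(\cL\otimes\cW_k)$ with $k\leq m$ and $|\mu|>R$. These lie in degrees $\leq0$. Passing to the colimit over $m$ exhibits $\DR(U_R,i^\dagger\Loc_G\bV^\lambda)$ as the cone of a map between complexes in degrees $\leq0$.
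\end{proof}

\section{Duality for Cuspidal Periods}\label{sec: duality}

In this section $\theta$ is an arbitrary involution. The map $i$ is not proper, and we show that cuspidal sheaves do not detect this.

\subsection{A Compactification}

Put $W=\Lambda^{\dim\fk}\fg$, and let $v\in W$ span $\det\fk$. Let $\ol X\subset\mathbb P(W)$ be the closure of the orbit of $[v]$. Its points are Lie subalgebras of $\fg$, each of which annihilates its own Pl\"ucker line.

By \cite{DCP}, there are finitely many orbits in $\ol X$. Each boundary orbit $\mathrm O$ contains a subalgebra $\fu\oplus(\fk\cap\mathfrak l)$, where $P=LU$ is a proper parabolic subgroup with $P\cap\theta(P)=L$. The radical of the Killing form on this subalgebra is $\fu$. So $\mathrm O$ maps to $G/P$, with fiber $\mathrm O_P\subset\mathbb P(W^U)$.

The Killing form induces an invariant quadratic form $q$ on $W$ with $q(v)\neq0$. The orbit $Gv$ is closed by Luna's criterion, since $N_G(K)/K$ is finite. Hence the boundary of $\ol X$ is the zero set of $q$.

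Let $\ol Y$ be the stack of pairs $(E,[s])$, where $E$ is a $G$-bundle and $s$ is a nonzero section of $W_E$, up to scale, with values in the affine cone over $\ol X$. The projection $\pi\colon\ol Y\to\Bun_G$ is proper. The function $q(s)$ is constant along $C$. Let $j\colon Y\to\ol Y$ be the open substack where it is nonzero, and let $\partial Y$ be the complement. The vector $v$ defines a finite \'etale map $\Bun_K\to Y$, and we write $\cE$ for the direct image of $\C$. Then
\begin{equation}\label{eqn: cone}
\mathrm{cone}(i_!\C\to i_*\C)=\pi_*\big(j_*\cE|_{\partial Y}\big).
\end{equation}

Stratify $\partial Y$ by the orbit $\mathrm O$ that contains the generic value of $s$. This generic value gives a reduction of $E$ to $P$, which extends over $C$. Stratify further by the degree of the reduction. Each stratum is the image of an open and closed substack of
\begin{equation}\label{eqn: stratum}
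\Bun_P\times_{\Bun_L}Y_L,
\end{equation}
where $Y_L$ classifies $L$-bundles with a section of $W^U$, up to scale, that lies generically over $\mathrm O_P$.

The map from this substack to the stratum is bijective. It is also proper. Indeed, consider the locus in Drinfeld's compactification of $\Bun_P$ where a generalized reduction of the given degree agrees generically with the reduction defined by $s$. This locus is closed, and over the stratum it consists of genuine reductions. So we may compute cohomology on \eqref{eqn: stratum}. By noetherian induction, only finitely many strata lie over a quasi-compact open substack of $\Bun_G$.

\subsection{The Boundary Is Eisenstein}

\begin{lem}\label{lem: constant}
The cohomology sheaves of $j_*\cE$ are constant on each fiber $\cZ$ of the projection from \eqref{eqn: stratum} to $Y_L$.
\end{lem}

\begin{proof}
The stack $\cZ$ is a fiber of $\Bun_P\to\Bun_L$. It is smooth and contractible, so it suffices to prove local constancy. Choose $c\in C$ with $s(c)\neq0$ on $\cZ$, and let $S\to\ol Y$ be a smooth affine chart on which $s(c)\neq0$.

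Let $\mathfrak T$ be the module of vector fields on $S$ that preserve the ideal of $q(s)$. A time dependent holomorphic combination of such fields integrates to local automorphisms of $S^{an}$ that preserve the boundary. Hence $j_*\cE$ is locally constant along its trajectories.

The module $\mathfrak T$ contains the fields tangent to the fibers of $S\to\ol Y$. It also contains fields obtained as follows. Near $S\times c$, the section $s$ defines a subbundle $\fh\subset\fg_E$ that annihilates $s$. Let $\eta$ be a section of $\fh$ on the punctured formal neighborhood of $c$. Regluing $E$ by $1+\varepsilon\eta$ leaves $s$ regular and does not change $q(s)$. This first order deformation of $S\to\ol Y$ lifts, by smoothness, to an element of $\mathfrak T$.

Over $\cZ$ we have $\fu_E\subset\fh$, and the deformation space $H^1(C,\fu_E)$ is spanned by polar parts at $c$. Since $\fh$ is locally free, its polar parts over $\cZ_S=\cZ\times_{\ol Y}S$ are $\cO_{\cZ_S}$-linear combinations of polar parts defined over $S$. So every local vector field on the smooth space $\cZ_S$ maps to an $\cO_{\cZ_S}$-linear combination of elements of $\mathfrak T$. Every small holomorphic disc in $\cZ_S$ therefore maps to a trajectory. A constructible complex that is locally constant along all discs is locally constant.
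\end{proof}

\begin{thm}\label{thm: duality}
For any involution $\theta$ and any irreducible $\sigma$, there are isomorphisms of finite dimensional complexes
\[
\Per(\cF_\sigma)\simeq R\Gamma(\Bun_K,i^!\cF_\sigma)[d_G-d_K]\simeq\Per(\bD\cF_\sigma)^*.
\]
\end{thm}

\begin{proof}
The second isomorphism is Verdier duality. For the first, put $\cF=\cF_\sigma$. Cuspidality says that $R\Gamma_c(\cZ,\bD\cF)=0$ for every $\cZ$ as in Lemma \ref{lem: constant}, and $\bD\cF$ is extended by zero from a quasi-compact open substack. By that lemma,
\[
R\Gamma_c(\partial Y,j_*\cE\otimes\pi^*\bD\cF)=0.
\]
In view of \eqref{eqn: cone}, this means that $\RHom(i_*\C,\cF)\simeq\RHom(i_!\C,\cF)$.

By (L1) and Serre duality at the smooth point $\sigma$, we have
\[
\RHom(\cG,\cF)\simeq\RHom(\cF,\cG)^*[-2d_G]
\]
for compact $\cG$. Since $\cF$ is compact, this extends to all $\cG$. Taking $\cG=i_*\C$ gives
\[
R\Gamma(\Bun_K,i^!\cF)\simeq\RHom(i^*\cF,\C)^*[-2d_G]\simeq R\Gamma_c(\Bun_K,i^*\cF)[2d_K-2d_G].
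\]
Both ends are computed on a quasi-compact stack, so they are finite dimensional in each degree. The left end is bounded below and the right end is bounded above.
\end{proof}

\section{General Structure of the Period Sheaf}

We now prove Theorem \ref{thm: main}. The involution is again split. By \eqref{eqn: DR is period} and Theorem \ref{thm: duality},
\begin{equation}\label{eqn: per}
\Per(\cF_\sigma)=\DR(U_R,i^\dagger\cF_\sigma)\qquad\text{for all large }R.
\end{equation}

\begin{thm}\label{thm: concentration}
For every irreducible $\sigma$, the complex $\Per(\cF_\sigma)$ is concentrated in degree zero. The restriction of $\bL(\cP)[d_K-d_G]$ to $\LS^\irr$ is a vector bundle whose fiber at $\sigma$ is $\Per(\cF_\sigma)^*$.
\end{thm}

\begin{proof}
By (L4), $\sigma=p(\chi)$ for some $\chi\in\Op^\lambda(C)$. Global opers form a closed subscheme of local opers. So we can choose finitely many elements of $\fz_\lambda$ that generate the maximal ideal of $\chi$ in $H^0(\cO_{\Op^\lambda(C)})$. Let $\cG$ be their Koszul complex on $\Loc_G\bV^\lambda$. It is a finite extension of shifts $\Loc_G\bV^\lambda[k]$ with $k\geq0$. By Theorem \ref{thm: upper bound}, $\DR(U_R,i^\dagger\cG)$ lies in degrees $\leq0$ for large $R$.

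The corresponding Koszul complex on $\Op^\lambda(C)$ is bounded and lies in degrees $\leq0$. Its cohomology has finite length and is supported at $\chi$, and its $H^0$ is $\C$. By (L3) there is thus a map $\cG\to\cF_\sigma$ whose fiber is a finite extension of shifts $\cF_\sigma[k]$ with $k\geq1$. If $m$ is the top nonzero degree of \eqref{eqn: per}, it follows that $H^m\DR(U_R,i^\dagger\cG)\neq0$. So $m\leq0$.

This bound also applies to $\bD\cF_\sigma=\cF_{\sigma'}$. By Theorem \ref{thm: duality}, $\Per(\cF_\sigma)$ therefore lies in degrees $\geq0$ as well.

The complex $\bL(\cP)|_{\LS^\irr}$ is perfect. This is proved in \cite[Section 2.1]{CW} by an argument that applies to any reductive subgroup. Namely, one may replace $\cP$ by its $!$-extension from a large quasi-compact open substack. That extension is bounded, and it is approximated by compact objects in any given range of degrees. Finally, $\bL$ followed by restriction to $\LS^\irr$ has bounded amplitude \cite{GLC1}.

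The dual of the fiber of $\bL(\cP)$ at $\sigma$ is
\[
\RHom(\cP,\cF_\sigma)=R\Gamma(\Bun_K,i^!\cF_\sigma)=\Per(\cF_\sigma)[d_K-d_G].
\]
A perfect complex whose fibers all lie in degree zero is a vector bundle.
\end{proof}

\begin{thm}\label{thm: rank}
The dimension of $\Per(\cF_\sigma)$ is $N$ if $w(\sigma)\in2\pi_1(G^\vee)$, and zero otherwise.
\end{thm}

\begin{proof}
By Theorem \ref{thm: concentration} and (L1), the dimension depends only on $w=w(\sigma)$. Call it $n(w)$. The Borel reduction of an oper in $\Op^\lambda(C)$ has degree $(2g-2)\rho-\lambda$. So we can choose a small $\lambda$ for which all these opers have topological type $w$. This $\lambda$ is trivial on $Z[2]$ exactly when $w\in2\pi_1(G^\vee)$.

These opers are irreducible, by the argument for regular opers in \cite[Section 3.1]{BD}. Indeed, a horizontal reduction to a proper parabolic subgroup is generically transverse to the oper reduction. For some nonzero dominant weight $\varpi$ of $G^\vee$, it would give a nonzero map from a line bundle of degree zero to one of degree $\langle\lambda-(2g-2)\rho,\varpi\rangle<0$.

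Choose $d_G$ modes $S_{j,-n}$ at $x$ whose symbols are linear coordinates on $\cA=\bigoplus_jH^0(C,\Omega^{e_j})$. Let $\cG$ be their Koszul complex on $\Loc_G\bV^\lambda$. The modes act by differential operators whose symbols are the Hitchin Hamiltonians, and the Hitchin map on $T^*\Bun_G$ is flat \cite{BD}. So $\cG$ is a holonomic $D$-module in degree zero, and its characteristic cycle is $\dim V_\lambda$ times the cycle of the nilpotent cone. The Hitchin map is smooth along the Kostant section. By (L5), $R\Gamma(\LS,\bL\cG)$ is therefore a vector space of dimension $\dim V_\lambda$.

By (L3), this vector space is the derived ring of functions on the zero locus of our modes in $\Op^\lambda(C)$. That locus is thus a finite scheme of length $\dim V_\lambda$. Hence $\cG$ is an extension of $\dim V_\lambda$ eigensheaves of irreducible local systems of type $w$, and for large $R$
\[
\chi\big(\DR(U_R,i^\dagger\cG)\big)=n(w)\dim V_\lambda.
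\]

We compute this Euler characteristic again, by the method of \cite[Section 4]{CW}. The complex $\DR(U_R,i^\dagger\Loc_G\bV^\lambda)$ is the cohomology of $\omega_{\Bun_G}^{-1/2}\otimes\ul{V_\lambda}$ tensored with the $D$-module direct image of $\omega_{U_R}$. The order filtration on this direct image is exhaustive and bounded below. Since the normal complex of $i$ is $R\Gamma(\fp)[1]$, the associated graded of the cohomology is the complex of Proposition \ref{prop: perfect}. Our modes act on it through the coordinates of $\cA$.

So $\DR(U_R,i^\dagger\cG)$ has a filtration whose associated graded is the derived fiber of that perfect complex at $0\in\cA$. This fiber is finite dimensional, and its Euler characteristic is the rank given in Proposition \ref{prop: perfect}. Dividing by $\dim V_\lambda$ gives $n(w)$.
\end{proof}

\section{The Symmetric Pair \texorpdfstring{$(\SL_n,\SO_n)$}{(SLn,SOn)}}

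For $G=\SL_n$ the split symmetric subgroup is $\SO_n$, and $\fp$ is the space of traceless symmetric matrices. The type of a $\PGL_n$-local system is an integer modulo $n$. Theorem \ref{thm: main} reads as follows.

\begin{cor}
Let $\sigma$ be an irreducible $\PGL_n$-local system on $C$. Then $H_c^k(\Bun_{\SO_n},i^*\cF_\sigma)$ vanishes unless $k=-\frac12(g-1)(n-1)(n+2)$. In that degree its dimension is
\[
\begin{cases}
2^{(2g-2)(n^2-1)}&\text{if $n$ is odd},\\
2^{(2g-2)(n^2-1)+1}&\text{if $n$ and $w(\sigma)$ are even},\\
0&\text{if $n$ is even and $w(\sigma)$ is odd}.
\end{cases}
\]
\end{cor}

\begin{remark}
The case $n=2$ can be checked against an $L$-function. For an irreducible $\SL_2$-local system $\wt\sigma$, the toric period of the eigensheaf on $\Bun_{\PGL_2}$ is the exterior algebra of $H^1(C,\wt\sigma)$ \cite{Lys,FW}. The space $H^1(C,\wt\sigma)$ has dimension $4g-4$. The map from the torus of $\SL_2$ to that of $\PGL_2$ induces squaring on the Picard stack. Its effect is to sum over the $2^{2g}$ lifts $\wt\sigma$ of $\sigma$ and to keep half of each exterior algebra. The total is $2^{2g}\cdot2^{4g-5}=2^{6g-5}$, in agreement with the corollary.
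\end{remark}

\end{document}
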